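\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{assertion}[theorem]{Assertion}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\wt}{\widetilde}
\newcommand{\ov}{\overline}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\Lim}{Lim}
\DeclareMathOperator{\Int}{Int}
\DeclareMathOperator{\dist}{dist}

\title{Finite topology minimal surfaces in three-manifolds\\ with nonnegative Ricci curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that a complete, embedded minimal annular end in a three-manifold $N$ with bounded geometry and nonnegative Ricci curvature is proper, unless $N$ is flat and the end is totally geodesic. In particular, the Colding--Minicozzi solution of the Calabi--Yau problem for embedded surfaces of finite topology holds in every simply connected $N$ of this kind, with no assumption of symmetry. As an application, in a closed, nonflat three-manifold with nonnegative Ricci curvature, every complete embedded minimal surface with finite genus and countably many ends is compact.
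\end{abstract}

\section{Introduction.}

In this paper we extend the properness theorem of Colding and Minicozzi~\cite{cm2} from $\R^3$ to three-manifolds with nonnegative Ricci curvature. An \emph{annular end} in a Riemannian three-manifold $N$ is a complete, injective minimal immersion of $E=\mathbb{S}^1\times[0,\infty)$ into $N$, which we identify with its image. We say that $N$ has \emph{bounded geometry} if it is complete, its injectivity radius is positive, and its curvature tensor and each covariant derivative of it are bounded.

\begin{theorem}\label{main}
Let $N$ be a three-manifold with bounded geometry and $\Ric\geq 0$, and let $E$ be an annular end in $N$. Then either $E$ is proper in $N$, or $N$ is flat and $E$ is totally geodesic.
\end{theorem}

The case $N=\R^3$ is due to Colding and Minicozzi. Properness for finite topology was later obtained by Meeks and Rosenberg~\cite{mr2} in products of a nonnegatively curved surface with $\R$, and by Meeks and P\'erez~\cite{mp} in simply connected homogeneous three-manifolds with nonnegative scalar curvature. These proofs depend on the symmetries of the ambient space. In~\cite{mp}, for instance, flux with respect to Killing fields is a key tool for excluding arbitrarily small necks. For surfaces of bounded curvature, where such necks are absent, see~\cite{bjo,ro}. In Theorem~\ref{main}, $N$ need not have any Killing field, and it may contain stable minimal surfaces on which an end could a priori accumulate.

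\begin{corollary}\label{cor}
Let $N$ be as in Theorem~\ref{main}, and suppose that it is simply connected or not flat. Let $M\subset N$ be a complete, connected, embedded minimal surface.
\begin{enumerate}
\item If $M$ has finite topology, then $M$ is proper in $N$.
\item If $N$ is compact and $M$ has finite genus and countably many ends, then $M$ is compact.
\end{enumerate}
\end{corollary}

\begin{remark}
Dense planes in flat three-tori show that the exception in Theorem~\ref{main} occurs. The hypothesis $\Ric\geq0$ cannot be replaced by positive scalar curvature (Colding and De Lellis~\cite{cd}, see also Remark~1.3 in~\cite{mp}). Nor can it be replaced by $\Ric\geq-\varepsilon$, since hyperbolic space contains nonproper, complete embedded minimal planes (Coskunuzer~\cite{cos}). We do not know whether bounded geometry is necessary. We also do not treat surfaces with infinitely many ends in open manifolds; for the Euclidean case see~\cite{mpr5}.
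\end{remark}

We write $B(p,r)$ and $B_E(x,r)$ for open balls in $N$ and in $E$, and $A$ for the second fundamental form of a surface. At points of $E$ at distance more than $1$ from $\partial E$, we let $I$ be the minimum of $1$ and the injectivity radius of $E$. The set $\Lim(E)$ consists of the limits in $N$ of divergent sequences in $E$, so $E$ is proper exactly when $\Lim(E)$ is empty.

\begin{definition}
A point $p\in N$ is a \emph{pinching point} of $E$ if it is the limit of a divergent sequence $x_n\in E$ with $I(x_n)\to0$. A surface is \emph{rigid} if it is complete and totally geodesic, and its unit normal satisfies $\Ric(\nu,\nu)=0$. A lamination of $N$ is \emph{rigid} if it is nonempty and its leaves are rigid.
\end{definition}

When $\Ric\geq 0$, a complete minimal surface with stable two-sided cover is rigid~\cite{fs,sy}. A rigid surface has nonnegative Gaussian curvature, so it and its covers are parabolic and have at most quadratic area growth.

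We now state the results on which the proof rests. The first is the genus zero case of the Local Picture Theorem on the Scale of Topology of Meeks, P\'erez and Ros~\cite{mpr4} (see Theorem~1.5 in~\cite{mp}), combined with the classification of properly embedded minimal planar domains~\cite{mpr2}.

\begin{theorem}\label{picture}
Let $E$ be an annular end in a three-manifold with bounded geometry, and let $x_n$ be a divergent sequence in $E$ with $I(x_n)\to0$. After passing to a subsequence, there are points $p_n\in E$ with $\dist_E(p_n,x_n)\to0$ and $\lambda_n=1/I(p_n)\to\infty$ such that:
\begin{enumerate}
\item The closure $M_n$ of the component of $E\cap B(p_n,n/\lambda_n)$ through $p_n$ is compact, and its diameter in $E$ tends to zero.
\item In normal coordinates at $p_n$ dilated by $\lambda_n$, the $M_n$ converge either smoothly and with multiplicity one to a catenoid or a Riemann minimal example, or to a parking garage structure with two columns.
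\end{enumerate}
\end{theorem}

In the last case the columns are vertical lines $l_1,l_2$ at distance one. Away from them, $M_n$ consists of two multivalued graphs which spiral together around each column and converge to the foliation by horizontal planes. Moreover, $M_n$ contains a simple closed curve, of rescaled length tending to $2$, which runs along a horizontal segment from $l_1$ to $l_2$ on one graph and returns on the other.

The proof in~\cite{mpr4} takes place in intrinsic unit balls about the $x_n$. The localization stated above is obtained by using balls of radius $\sqrt{I(x_n)}$ instead.

\begin{theorem}\label{tools}
Let $E$ be an annular end in a three-manifold $N$ with bounded geometry.
\begin{enumerate}
\item {\rm (Lamination closure~\cite{mr2}, stability of limit leaves~\cite{mpr1}.)} If an open set $U\subset N$ contains no pinching point, then $\ov{E}$ is a minimal lamination in $U-\partial E$, and $\Lim(E)$ is a minimal lamination in $U$ whose leaves have stable two-sided covers. If $E\subset U$, then $\Int(E)$ is either disjoint from $\Lim(E)$ or contained in one of its leaves.
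\item {\rm (One-sided curvature estimate~\cite{cm1}, chord-arc property~\cite{cm2,mr2}.)} Given $c>0$, there are $\varepsilon,C>0$ with the following property. If $I\geq c$ on $B_E(x,c)$, and a complete totally geodesic surface disjoint from $E$ meets $B(x,\varepsilon)$, then $|A|(x)\leq C$.
\item {\rm (Removable singularities~\cite{mpr3}.)} A minimal lamination of $B(p,r)-\{p\}$ on which $|A|\dist(p,\cdot)$ is bounded extends to a minimal lamination of $B(p,r)$.
\end{enumerate}
\end{theorem}

The proof of Theorem~\ref{main} goes as follows. A nonproper end accumulates on a rigid lamination $\cL$, and the difficulty is to rule out small necks near $\cL$. For homotopically nontrivial necks we use the flux of a superharmonic function of the distance to $\cL$. A homotopically trivial neck bounds a disk, and we compare the maximum principles on this disk for the distance to $\cL$ and for a Busemann function. When no ray is available, we use stable barriers instead. Once the necks are excluded, a half-space argument applies.

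\section{Rigid laminations and stable barriers.}

From now on, $N$ has bounded geometry and $\Ric\geq0$. Passing to a double cover of $N$, and of $E$ if necessary, we assume that $N$ is orientable.

For a rigid surface $L$ with universal cover $\wt L$, let $\Phi(x,s)=\exp_x(s\nu)$, $x\in\wt L$. Fix $t_0>0$, small in terms of $N$, so that on the \emph{collar} $\wt L\times[-4t_0,4t_0]$ the following hold:
\begin{itemize}
\item $\Phi$ is a local diffeomorphism, and the induced metric is within a factor $2$ of the product metric;
\item $|\Hess s|\leq1$;
\item complete totally geodesic surfaces which do not cross $L$ are nearly horizontal.
\end{itemize}
We call $s$ the \emph{height over $L$}, and its level sets \emph{slices}. The Riccati equation $\partial_s\Delta s=-|\Hess s|^2-\Ric(\partial_s,\partial_s)$ shows that $\Delta s\leq0$ for $s\geq0$. It also gives:
\begin{quote}
(P) If the slice $\{s=a\}$ is minimal, then the metric is a product between heights $0$ and $a$.
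\end{quote}

\begin{lemma}\label{super}
Let $\Sigma\subset N$ be a minimal surface, and let $f$ be a smooth function with $|\nabla f|=1$, $\Hess f\leq C$ and $\Delta f\leq\eta$, where $C,\eta\geq0$. Then
\begin{equation}\label{lap}
\Delta_\Sigma f\leq\eta+C|\nabla_\Sigma f|^2.
\end{equation}
If $\Sigma$ is disjoint from a rigid lamination $\cL$, $d=\dist(\cdot,\cL)$ and $0<t\leq t_0$, then $h=1-e^{-\min(d,t)}$ is superharmonic on $\Sigma$.
\end{lemma}

\begin{proof}
Choose a unit tangent vector $e$ of $\Sigma$ orthogonal to $\nabla f$, and write $|\nabla_\Sigma f|=\sin\alpha$. Since $\Hess f(\nabla f,\cdot)=0$,
\[
\Delta_\Sigma f=\cos^2\alpha\,\Delta f+\sin^2\alpha\,\Hess f(e,e),
\]
which gives~\eqref{lap}. At a point where $d<t$, the height $s$ over a nearest leaf is an upper support function for $d$, and~\eqref{lap} gives $\Delta_\Sigma(1-e^{-s})\leq0$. At the other points a constant is an upper support function for $h$. So $h$ is superharmonic in the barrier sense~\cite{ca}, and hence as a distribution.
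\end{proof}

\begin{lemma}\label{parallel}
Let $\cL$ be a rigid lamination.
\begin{enumerate}
\item In the collar of any leaf, $\Phi^{-1}(\cL)\cap\{|s|<t_0\}$ is a union of slices.
\item If some leaf is not properly embedded, then $N$ is flat and not simply connected.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix a normal geodesic $c(s)=\Phi(x,s)$ and a number $t<t_0$, and let $T=\{s\in[0,t]: c(s)\in\cL\}$. For $s\in T$, let $\theta(s)$ be the angle between $c'(s)$ and the normal line of $\cL$. For item~1 it suffices to show that $\theta$ is constant, since $\theta(0)=0$.

First suppose that $(s,s')$ is a complementary interval of $T$. Then $c(s)$ lies on a boundary component $S$ of the metric completion of a component of $N-\cL$. On $S$, let $\tau$ be the distance across this component to the next local sheet of $\cL$, truncated at $t_0$. By Lemma~\ref{super}, applied locally to that sheet, $1-e^{-\tau}$ is superharmonic on $S$. As $S$ is parabolic, $\tau$ is constant, and it is less than $t_0$. By (P), the region between the two sheets is a product. Hence $\theta(s)=\theta(s')$.

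Next we claim that $|\theta(s)-\theta(s')|=o(|s-s'|)$, uniformly for $s,s'\in T$. Consider pairs $s_k\neq s_k'$ converging to $s_*$, and let $L_*$ be the leaf through $c(s_*)$. The sheets through $c(s_k)$ and $c(s_k')$ are disjoint graphs $u_k,u_k'$ over domains which exhaust $\wt L_*$. By the Harnack inequality, a subsequence of the normalized differences converges to a positive Jacobi function on $\wt L_*$. This function is harmonic because $L_*$ is rigid, and so it is constant. Therefore $|\nabla(u_k-u_k')|=o(|u_k-u'_k|)$ on compact sets. Since the normal is parallel along each leaf, the claim follows.

We can partition $T$ so that each pair of consecutive points either bounds a complementary interval or is as close as we wish. The last two paragraphs then show that $\theta$ is constant.

Now let $L_0$ be a leaf which is not proper. By item~1, the collar of some leaf contains three slices, at heights $0<s_1<s_2<s_3$, which are mapped onto $L_0$. By (P), on either side of $L_0$ the normal geodesics sweep out a product slab and return orthogonally to $L_0$. Iterating, we see that the normal exponential map is a local isometry from the product $\wt L_0\times\R$ to $N$. It is thus a covering map, and it is not injective.

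Suppose that $\wt L_0$ is not flat. Then its curvature measure is finite and nonzero, so its isometry group is compact. The deck group preserves the splitting, and therefore it acts discretely on the factor $\R$. This makes $L_0$ proper, a contradiction.
\end{proof}

The next lemma is the usual barrier construction~\cite{my}.

\begin{lemma}\label{barrier}
Let $W\subset N$ be a relatively compact smooth domain. Let $Q,Q'$ be disjoint compact subsets of $\ov W$ which are the traces of an embedded minimal surface and of a minimal lamination, both without boundary near $\ov W$. Then there is a two-sided stable minimal surface $\Sigma$, properly embedded in $W$, such that:
\begin{enumerate}
\item $\Sigma$ meets every arc in $W$ from $Q$ to $Q'$.
\item Each component of $\Sigma$ is disjoint from $Q\cup Q'$ or contained in it.
\end{enumerate}
We may also require that $\Sigma$ stay away from any components of $\partial W$ which are disjoint from $Q$ and mean convex with respect to $W$.
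\end{lemma}

\begin{proof}
Cut $W$ along $Q\cup Q'$, and take the metric completion of the components adjacent to $Q$. Minimize area among boundaries which separate the faces coming from $Q$ from those coming from $Q'$. The boundary is left free on $\partial W$, except that the designated mean convex components are counted with $Q'$. All these faces are barriers. So a minimizer is a smooth stable surface, and each of its components that touches a face is contained in that face. Finite area and the curvature estimate for stable surfaces~\cite{sc} give properness.
\end{proof}

\begin{lemma}\label{limits}
Let $\Sigma_n$ be two-sided stable minimal surfaces, properly embedded in open sets which exhaust $N-\{p\}$. Then a subsequence converges in $N-\{p\}$ to a lamination whose closure is empty or is a rigid lamination of $N$. The same holds, with limit in $\R^3$, for rescalings of $N$ by factors tending to infinity.
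\end{lemma}

\begin{proof}
By~\cite{sc} and Proposition~B.1 in~\cite{cm1}, a subsequence converges to a minimal lamination with $|A|\dist(p,\cdot)$ bounded near $p$. It extends across $p$ by Theorem~\ref{tools}. We check that each leaf $L$ has stable two-sided cover.

For limit leaves this is~\cite{mpr1}. If $L$ is not a limit leaf, then over any compact domain of $L-\{p\}$ the nearby part of $\Sigma_n$ is a finite covering. Being embedded and two-sided, it consists of graphs over the two-sided cover of the domain. So the two-sided cover of $L-\{p\}$ is stable, and points have zero capacity.
\end{proof}

We will also use the \emph{$(2,0)$ sets} of White~\cite{wh}. A relatively closed subset $Z$ of an open set is a $(2,0)$ set if, whenever the restriction to $Z$ of a smooth function $f$ has a local maximum, the sum $\mathrm{Tr}_2 f$ of the two smallest eigenvalues of $\Hess f$ is nonpositive there. We need three properties.
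\begin{itemize}
\item[(W1)] Properly embedded minimal surfaces are $(2,0)$ sets, and so are limits of $(2,0)$ sets.
\item[(W2)] A $(2,0)$ set which lies on one side of a connected minimal surface and touches it contains that surface.
\item[(W3)] If $Z$ is closed, $p$ is a nonisolated point of $Z$, and $Z$ is a $(2,0)$ set away from $p$, then it is a $(2,0)$ set.
\end{itemize}
The first two are proved in~\cite{wh}. For (W3), suppose that $f|_Z$ has a local maximum at $p$ and $\mathrm{Tr}_2f(p)>0$. We may assume that the maximum is strict. If $r=\dist(p,\cdot)$, then $\mathrm{Tr}_2\log r$ is bounded below. For small $\delta>0$, the function $f+\delta\log r$ has a local maximum on $Z-\{p\}$ near $p$, at which $\mathrm{Tr}_2>0$. This is a contradiction.

Finally, we extract from Theorem~\ref{picture} the information that we need. In the setting of that theorem, choose simple closed curves $\gamma_n\subset M_n$ which converge to the waist of the catenoid or to a horizontal circle on the Riemann example. In the parking garage case, take the curves described after the theorem. The numbers $\lambda_n\,\mathrm{length}(\gamma_n)$ are bounded.

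Pick $q_n\in\gamma_n$, put $B_n(K)=B(q_n,K/\lambda_n)$, and use normal coordinates $y$ at $q_n$ dilated by $\lambda_n$. We say that subsets $G_n\subset E$ \emph{escape in the direction} $v\in\mathbb{S}^2$ if for each $a>0$ there is a $K$ such that, for large $n$, some path in $G_n\cap B_n(K)$ joins $\gamma_n$ to a point with $\langle y,v\rangle>a$.

\begin{lemma}\label{escape}
\begin{enumerate}
\item $E$ escapes in every direction. Consequently, if $E$ is disjoint from a rigid lamination $\cL$, then $\lambda_n\dist(q_n,\cL)\to\infty$.
\item Let $G_n$ be the closure of either component of $E-\gamma_n$. After passing to a subsequence, the $G_n$ escape in every direction with at most one exception.
\end{enumerate}
\end{lemma}

\begin{proof}
None of the three limits lies in a half-space, which gives the first statement of item~1. If $\lambda_n\dist(q_n,\cL)$ were bounded along a subsequence, the rescaled nearest leaves would converge to a plane, and $E$ would cross them.

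In the first two cases, item~2 holds because half of a catenoid or of a Riemann example lies in half-spaces with only one outer normal direction.

In the third case, consider the cylinder of radius $1/2$ about $l_1$. It meets the two multivalued graphs in two spirals, and $\gamma_n$ crosses each spiral exactly once. So $G_n$ contains half of a spiral. Along a subsequence, these halves all ascend or all descend through arbitrarily large heights. At heights other than that of $\gamma_n$, the nearly horizontal sheets through them extend arbitrarily far without meeting $\gamma_n$. Only one vertical direction can be exceptional.
\end{proof}

\section{Proof of Theorem~\ref{main} and Corollary~\ref{cor}.}

Replacing $E$ by a smaller annular end changes neither $\Lim(E)$ nor the pinching points. In particular, a closed set disjoint from $\Int(E)$ can be assumed to be disjoint from $E$. When a rigid lamination $\cL$ is given, $d$ denotes the distance to $\cL$.

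Our first step is to place each pinching point on a rigid lamination. The idea of finding stable leaves through singular points goes back to the work of Colding and Minicozzi.

\begin{assertion}\label{a1}
Every pinching point $p$ lies on a rigid lamination $\cL\subset\ov E$ which is disjoint from $\Int(E)$.
\end{assertion}

\begin{proof}
The Gaussian curvature of $E$ is bounded above. Hence there are simple geodesic loops in $E$, with lengths tending to zero, which diverge in $E$ and converge to $p$. After passing to a subsequence, they are pairwise far apart in $E$, and they are all homotopically trivial or all nontrivial. In the first case let $Q_n$ be the disks they bound. In the second case let $Q_n$ be the annuli between successive disjoint pairs of them. We may assume that the $Q_n$ are pairwise disjoint and diverge in $E$.

Fix a small $r_0>0$. We claim that $Q_n\not\subset B(p,r_0)$ for large $n$. Otherwise the divergence theorem, applied to $\dist(p,\cdot)^2$, gives $\mathrm{Area}(Q_n)\to0$. For disks this contradicts the Gauss--Bonnet formula, since the total curvature of $Q_n$ is at least $\pi$. The annuli contain intrinsic balls of a fixed radius, whose areas are bounded below by monotonicity. This proves the claim.

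Choose smooth domains $W_n$ which exhaust $N-\{p\}$ and whose closures miss $\partial Q_n\cup\partial Q_{n+1}$. Apply Lemma~\ref{barrier} to $Q_n$ and $Q_{n+1}$ in $W_n$, and call the resulting surface $\Sigma_n$. For $0<r<r_0$ and large $n$, both $Q_n$ and $Q_{n+1}$ meet $\partial B(p,r)$, and so $\Sigma_n$ meets it too. By Lemma~\ref{limits}, a subsequence of the $\Sigma_n$ converges to a rigid lamination with a leaf $L$ through $p$. Let $\cL=\ov L$.

Along a further subsequence, the $Q_n$ converge to a closed set $Z\subset\ov E$. By (W1), $Z$ is a $(2,0)$ set away from $p$, and by the claim $p$ is a nonisolated point of $Z$.

Let $x\in Z\cap\cL$ with $x\neq p$. In a small ball $B$ about $x$, the disk $\Delta$ of $\cL$ through $x$ is a limit of disks $\Delta_n\subset\Sigma_n$ which divide $B$. Choose components $C_n$ of $Q_n\cap B$ with points converging to $x$. Each $C_n$ lies in a closed side of $\Delta_n$. By (W1) and (W2),
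\begin{equation}\label{contains}
\text{every subsequential limit of the $C_n$ contains $\Delta$.}
\end{equation}
Thus $Z\cap(L-\{p\})$ is open and closed in $L-\{p\}$.

Suppose that this set is empty. In a small ball about $p$, the part of $Z$ on one of the closed sides of $L$ has $p$ as a nonisolated point, and it is a $(2,0)$ set away from $p$. By (W3) and (W2) it contains a disk of $L$, a contradiction. So $L\subset Z$, and therefore $\cL\subset Z\subset \ov E$.

Finally, suppose that $\Int(E)$ meets a leaf of $\cL$. It is not contained in that leaf, because a totally geodesic end has no pinching points. So the two surfaces meet transversely at some point $x\neq p$. Shrink $B$ so that it is divided by a disk $\Delta'\subset E$ through $x$. For large $n$, the $C_n$ are disjoint from $\Delta'$, so a subsequence of them lies on one side of $\Delta'$. This contradicts~\eqref{contains}.
\end{proof}

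The following assertion replaces the conservation of Killing flux.

\begin{assertion}\label{a2}
Let $\cL$ be a rigid lamination disjoint from $E$, with $\inf_Ed=0$. Then there is an $m>0$ such that, outside a compact subset of $E$, every homotopically nontrivial closed curve has length at least $m$.
\end{assertion}

\begin{proof}
Take $t<\min(t_0,\dist(\partial E,\cL))$, and let $h$ be as in Lemma~\ref{super}. Then $h$ is $1$-Lipschitz, constant near $\partial E$ and not constant on $E$. So the measure $\mu=-\Delta_Eh\geq0$ is nonzero. Choose a compact subannulus $E_0\supset\partial E$ with $m=\mu(E_0)>0$.

It suffices to consider a simple, piecewise smooth, nontrivial curve $\gamma\subset E-E_0$. On the annulus $E_\gamma$ between $\partial E$ and $\gamma$, put $\chi=\min(1,\dist_E(\cdot,\gamma)/\delta)$. For small $\delta$,
\[
m\leq\int_{E_\gamma}\chi\,d\mu=\int_{E_\gamma}\langle\nabla h,\nabla\chi\rangle
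\leq\frac1\delta\,\mathrm{Area}\{x\in E_\gamma:\dist_E(x,\gamma)<\delta\}.
\]
Letting $\delta\to0$, we get $m\leq\mathrm{length}(\gamma)$.
\end{proof}

Next comes a half-space argument, modeled on Lemma~1.3 in~\cite{mr1}.

\begin{assertion}\label{a3}
Suppose that $\cL=\Lim(E)$ is a rigid lamination disjoint from $E$. Then there is no $c>0$ such that $I\geq c$ on $E\cap\{d<c\}$.
\end{assertion}

\begin{proof}
Suppose that there is such a $c$. Fix a leaf $L$, and let $\wt E=\Phi^{-1}(E)$ in its collar. By item~2 of Theorem~\ref{tools}, $E$ has bounded curvature near $\cL$. Also, $\wt E$ misses the slice $\{s=0\}$. So for $t<t_0$ small, $\wt E\cap\{|s|<2t\}$ has no boundary and consists locally of graphs of slope at most $1$ over disks of a uniform radius. Since $E$ accumulates on $L$, after choosing the sign of $\nu$ there is a component $C$ of $\wt E\cap\{0<s<t\}$.

We claim that $C$ projects injectively to $\wt L$. Otherwise a path in $C$ joins two points $(x_0,a_0)$ and $(x_0,a_1)$ with $a_1<a_0$. It projects to a loop $\alpha$. As $\wt E$ is embedded and misses $\{s=0\}$, the loop $\alpha$ also lifts starting at $(x_0,a_1)$. The new lift stays below the previous one, and it ends at some height $a_2<a_1$. Repeating this, we get heights $a_k$ decreasing strictly to a limit $a_\infty\geq0$.

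Then $\Phi(x_0,a_\infty)\in\Lim(E)$. By Lemma~\ref{parallel}, the slice at height $a_\infty$ is mapped into $\cL$. The sheets of $\wt E$ through $(x_0,a_k)$ converge to this slice. For large $k$, they are graphs over a fixed compact, simply connected domain which contains $\alpha$. Hence $a_{k+1}=a_k$, a contradiction which proves the claim.

So $C$ is a graph of bounded slope over a domain of $\wt L$, and its height tends to $t$ at the boundary of the domain. By~\eqref{lap}, $u=e^{-s}-e^{-t}$ is a bounded, positive, subharmonic function on $C$ with zero boundary values. For every compactly supported Lipschitz function $\varphi$ on $\wt L$, regarded as a function on $C$, we then have
\[
\int_C\varphi^2|\nabla u|^2\leq4\int_Cu^2|\nabla\varphi|^2 .
\]
As $\wt L$ is parabolic, the right side can be made arbitrarily small while $\varphi=1$ on a given compact set. Thus $u$ is constant, and $C$ is an entire slice. This is impossible, since $E$ is connected and has nonempty boundary.
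\end{proof}

We now exclude ends trapped by rigid spheres. This is the case in which Busemann functions are not available.

\begin{assertion}\label{a4}
If $N$ is simply connected, then $\Int(E)$ does not lie in a relatively compact domain $\Omega$ bounded by rigid spheres.
\end{assertion}

\begin{proof}
Suppose that it does. By Lemma~\ref{parallel}, every leaf of a rigid lamination contained in $\ov\Omega$ is compact. It is either a component of $\partial\Omega$ or disjoint from $\partial\Omega$. A compact, connected manifold with $\Ric\geq0$ and disconnected minimal boundary is the product of a surface with an interval~\cite{ka}. Hence all these leaves are parallel spheres in a product collar of one boundary sphere.

The union of those spheres which miss $\Int(E)$ is closed, by the maximum principle. Cut $\Omega$ along this union, and keep the component that contains $\Int(E)$. By Assertion~\ref{a1}, the new domain $\Omega$ contains no pinching point. We may assume that $E\subset\Omega$.

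It suffices to prove that $\partial\Omega$ contains no pinching point either. Indeed, $I$ is then bounded below, and $\Lim(E)$ is a rigid lamination by Theorem~\ref{tools}. Its leaves are spheres, so none of them contains $E$, and Assertion~\ref{a3} gives a contradiction.

So let $p$ be a pinching point on a component $L$ of $\partial\Omega$, and put $d=\dist(\cdot,\partial\Omega)$. The end $E$ is not stable, since otherwise it would have bounded curvature and no pinching points. By Theorem~\ref{tools}, $\ov E$ is a lamination in $\Omega-\partial E$, and we may assume that $E\cap\Lim(E)=\emptyset$.

Take $\gamma_n,q_n,\lambda_n$ as in Lemma~\ref{escape}, with $q_n\to p$. Recall that $\lambda_nd(q_n)\to\infty$. By Assertion~\ref{a2}, $\gamma_n$ bounds a disk $D_n\subset E$ for large $n$. By item~2 of Lemma~\ref{escape} and the convex hull property, $D_n$ leaves a ball $B(p,r_0)$ of fixed radius.

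\medskip\noindent
{\bf Step 1: For fixed $K$ and large $n$, the set $E\cap\ov{B_n(K)}$ is contained in a compact disk of $\Int(E)$.}

Choose $K_n\to\infty$ with $K_n\leq n/2$ and $\ov{B_n(K_n)}\subset\Omega-\partial E$. Let $Q\subset M_n$ be the component of $E\cap\ov{B_n(K_n)}$ which contains $\gamma_n$, and let $Q'$ be the rest of $\ov E\cap\ov{B_n(K_n)}$.

Suppose that $Q'$ meets $\ov{B_n(K)}$ for infinitely many $n$. Then Lemma~\ref{barrier} gives stable surfaces in $B_n(K_n)$ which meet $\ov{B_n(K)}$. By Lemma~\ref{limits}, they contain sheets which converge to a plane after rescaling. By item~1 of Lemma~\ref{escape}, paths in $Q$ cross these sheets from one side to the other. This contradicts item~2 of Lemma~\ref{barrier}.

Hence $E\cap\ov{B_n(K)}\subset M_n\subset B_E(q_n,\rho_n)$ for some $\rho_n\to0$. The fundamental group of $B_E(q_n,2\rho_n)$ is generated by loops of length at most $5\rho_n$. These loops are trivial in $E$ by Assertion~\ref{a2}. Step~1 follows.

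\medskip\noindent
{\bf Step 2: Construction of a stable sheet parallel to $L$.}

Fix $K_0$ with $\gamma_n\subset B_n(K_0)$, and fix a smooth neighborhood $U$ of $\partial E$ with $\ov U\subset\Omega$. Choose $t_n\to0$ smaller than the minimum of $d$ on $D_n$, on $\ov{B_n(K_0)}$, and on an arc in $E-\Int(D_n)$ from $\gamma_n$ to $\partial E$. The level set $\{d=t_n\}$ is mean convex with respect to
\[
W_n=(\Omega\cap\{d>t_n\})-\big(\ov{B_n(K_0)}\cup\ov U\big).
\]
Apply Lemma~\ref{barrier} in $W_n$ to $D_n$ and $\ov E-D_n$. We obtain a stable surface $\Sigma_n$ which stays away from $\{d=t_n\}$.

Let $r=\dist(q_n,\cdot)$. For fixed small $\rho$ and large $n$, the connected set $\{r=\rho\}\cap W_n$ meets both $D_n$ and $E-D_n$, so it meets $\Sigma_n$. A subsequence of the $\Sigma_n$ therefore converges, away from $p$ and $\ov U$, to a lamination in $\ov\Omega$ which has $p$ in its closure. This lamination extends across $p$. Its leaf through $p$ lies on one side of $L$, and so it is $L$. Since the complement of a disk in $L$ is simply connected, for each small $\delta$ and large $n$ the surface $\Sigma_n$ contains a graph over $L-B(p,\delta/2)$. These graphs converge to zero.

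There are $K>K_0$ and $\delta>0$ such that, for large $n$,
\[
r|A|\leq\tfrac12\quad\text{on }\Sigma_n\cap\{K/\lambda_n\leq r\leq\delta\}.
\]
If not, rescaling at the offending points would contradict Lemma~\ref{limits}, because rigid laminations of $\R^3$ consist of planes. We take $\delta$ so small that $d>4\delta$ on $U$ and $d$ is smooth on $\Omega\cap\{d<4\delta\}$. In the above range, all critical points of $r$ on $\Sigma_n$ are nondegenerate local minima.

The part of our graph where $r\geq\delta$ is a disk with boundary on $\{r=\delta\}$. Follow it inward. By Morse theory, the component $\Sigma_n^0$ of $\Sigma_n-B_n(K)$ which contains it is either a sphere or a disk with boundary on $\partial B_n(K)$. In the second case, add a disk in $\partial B_n(K)$. In both cases we get a closed surface $T\subset\Omega\cap\{d<2\delta\}$.

\medskip\noindent
{\bf Step 3: The contradiction.}

Fix a large $n$. Consider a path which leaves $L$ along a normal segment far from $p$, and then runs to $\partial E$ inside $\{d>2\delta\}$. It crosses $T$ exactly once. As $N$ is simply connected, $T$ separates $L$ from $\partial E$.

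Let $V$ be the complement in $E$ of the disk given by Step~1. This is a connected set which misses $\ov{B_n(K)}$. It contains $\partial E$ and the points $q_j$ for large $j$. Since $q_j\to p\in L$, the set $V$ meets $T$, and hence it meets $\Sigma_n^0$. By item~2 of Lemma~\ref{barrier}, $V\cap\Sigma_n^0$ is open and closed in $V$. Thus $\partial E\subset V\subset\Sigma_n^0$, which is absurd.
\end{proof}

\begin{assertion}\label{a5}
If $\cL$ is a rigid lamination disjoint from $E$, then there is a $c>0$ such that $I\geq c$ on $E\cap\{d<c\}$.
\end{assertion}

\begin{proof}
Let $\Omega$ be the component of $N-\cL$ which contains $E$, and let $X$ be the universal cover of its metric completion. This is a complete manifold with totally geodesic boundary and $\Ric\geq0$.

Suppose first that $X$ is compact. Then its boundary components are spheres. A component of the preimage of $\Omega$ in the universal cover of $N$ is then a relatively compact domain bounded by rigid spheres. It contains a finite cover of $E$, which contradicts Assertion~\ref{a4}. So $X$ is not compact.

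Suppose now that there are points $x_n\in E$ with $d(x_n)\to0$ and $I(x_n)\to0$. They diverge in $E$. Take $\gamma_n,q_n,\lambda_n$ as in Lemma~\ref{escape}, so that $d(q_n)\to0$ and $\lambda_nd(q_n)\to\infty$. Choose $C_0$ with $\mathrm{length}(\gamma_n)\leq C_0/\lambda_n$. By Assertion~\ref{a2}, $\gamma_n$ bounds a disk $D_n\subset E$ for large $n$. We will find two different directions in which the $D_n$ do not escape, contradicting Lemma~\ref{escape}. We pass to subsequences as needed.

\medskip\noindent
{\bf The first direction.} By Lemma~\ref{super} and the minimum principle, $d\geq d(q_n)-C_0/\lambda_n$ on $D_n$. Let $s_n$ be the height over a leaf nearest to $q_n$. Let $e_n=\nabla s_n(q_n)$, and assume that $e_n\to e$. For each $K$, on $B_n(K)$ we have
\[
d\leq s_n=d(q_n)+\lambda_n^{-1}\big(\langle y,e\rangle+o(1)\big).
\]
So $\langle y,-e\rangle\leq C_0+o(1)$ on $D_n\cap B_n(K)$. The $D_n$ do not escape in the direction $-e$.

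\medskip\noindent
{\bf The second direction.} Lift $D_n$ to $X$. Let $\sigma_n$ be a ray in $X$ starting at $q_n$, and let
\[
b_n=\lim_{T\to\infty}\big(T-\dist_X(\cdot,\sigma_n(T))\big)
\]
be its Busemann function. Since $\partial X$ is totally geodesic, rays which start in the interior of $X$ stay in the interior.

Let $\sigma$ be a ray asymptotic to $\sigma_n$ from an interior point $x$. For $T\geq1$, the function $\beta=b_n(x)+T-\dist_X(\cdot,\sigma(T))$ is a smooth lower support function for $b_n$ at $x$. By comparison, it satisfies $\Delta\beta\geq-2/T$ and $\Hess\beta\geq-C$ at $x$, where $C>0$ depends only on $N$. Applying~\eqref{lap} to $-\beta$, we get
\[
\Delta_{D_n}e^{C\beta}\geq-\frac{2C}{T}\,e^{C\beta}\quad\text{at }x\in D_n.
\]
As $T$ is arbitrary, $e^{Cb_n}$ is subharmonic on $D_n$ in the barrier sense. The function $b_n$ is $1$-Lipschitz and vanishes at $q_n$, so the maximum principle gives $b_n\leq C_0/\lambda_n$ on $D_n$.

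Assume that $\sigma_n'(0)\to w$. For fixed $K$ and large $n$, the ball $B_n(K)$ lies in $\Omega$ and lifts isometrically to $X$. Let $y$ be a point joined to $\gamma_n$ by a path in $D_n\cap B_n(K)$. For each fixed $S>0$ we have $b_n(\sigma_n(S/\lambda_n))=S/\lambda_n$, and therefore
\[
C_0\geq\lambda_nb_n(y)\geq S-|y-Sw|-o(1).
\]
As $S\to\infty$, $S-|y-Sw|$ tends to $\langle y,w\rangle$ uniformly for $|y|\leq K$. So the $D_n$ do not escape in the direction $w$.

\medskip
It remains to see that $w\neq-e$. The projection of $\sigma_n$ to $N$ never meets $\cL$. Since $|\Hess s_n|\leq1$, for $0<\tau<t_0$ we get
\[
0<s_n(\sigma_n(\tau))\leq d(q_n)+\tau\langle\sigma_n'(0),e_n\rangle+\tfrac12\tau^2.
\]
Letting $n\to\infty$ and then $\tau\to0$, we find $\langle w,e\rangle\geq0$. Hence $w\neq-e$, and the assertion is proved.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Suppose that $E$ is not proper. By Assertion~\ref{a1}, a pinching point would lie on a rigid lamination disjoint from $\Int(E)$, and this is excluded by Assertion~\ref{a5}. So $E$ has no pinching points. By Theorem~\ref{tools}, $\Lim(E)$ is a nonempty lamination whose leaves have stable two-sided covers. Hence it is rigid.

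By Assertions~\ref{a3} and~\ref{a5}, $\Int(E)$ cannot be disjoint from $\Lim(E)$. Therefore $E$ is contained in a leaf $L_0$ of $\Lim(E)$, and in particular it is totally geodesic. As $E$ is complete and has compact boundary, it is proper in $L_0$. So $L_0$ is not proper in $N$, and $N$ is flat by Lemma~\ref{parallel}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
Totally geodesic ends in $\R^3$ are proper. Thus, under the hypotheses of the corollary, Theorem~\ref{main} shows that every annular end in $N$ is proper. A surface of finite topology is the union of a compact set and finitely many annular ends, which proves item~1.

For item~2, suppose that $M$ is not compact. Its space of ends is nonempty, compact and countable, so it has an isolated point. Since $M$ has finite genus, this end is annular, and hence it is proper. That is impossible when $N$ is compact.
\end{proof}

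\end{document}
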